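\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\IP}{\mathbb P}
\newcommand{\DP}{\mathrm P}
\newcommand{\BP}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\om}{\omega}
\newcommand{\dd}{\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\sH}{\mathsf H}
\newcommand{\sm}{\mathsf m}
\newcommand{\vs}{\varsigma}
\newcommand{\cvlaw}{\stackrel{(d)}{\longrightarrow}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{\textbf{KPZ Universality at Every Temperature for Brownian Directed Polymers in Poisson Environment}}
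\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Brownian directed polymer in a Poisson environment in dimension $1+1$, with arbitrary fixed intensity, radius and non-zero inverse temperature. We prove that the free energy has GOE Tracy--Widom fluctuations of order $t^{1/3}$, which settles a conjecture stated by Cosco. The point-to-point free energy converges to the parabolic Airy$_2$ process, and the endpoint has the universal limit law on the scale $t^{2/3}$. The starting point is a Poisson integration by parts, in which two polymers interact only until they first meet.

\smallskip\noindent
\textit{AMS subject classifications.} 60K37, 60F05, 82D60.\\
\textbf{Key words.} Directed polymers, KPZ universality, Tracy--Widom distribution, Mecke formula.
\end{abstract}

\tableofcontents

\section{Introduction}

A directed polymer is a random path whose law is reweighted by the impurities that it meets. In one space dimension, its large scale fluctuations should depend neither on the nature of the impurities nor on the temperature. We confirm this prediction for a Brownian path among Poisson points.

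\subsection{The model and its context}

Let $(B_t)_{t\ge0}$ be a standard Brownian motion on $\R$, with law $\DP$. Let $\om$ be a Poisson point process on $\R\times\R$ with intensity $\nu\,\dd s\,\dd x$ and law $\IP$. We write $\IP[X]$ for an expectation, and likewise for other measures. Given $r>0$, the tube around a path is
\[
V_{s,t}(B)=\{(u,x):\ s<u\le t,\ |x-B_u|\le r/2\}.
\]
For $\beta\in\R$, the \emph{partition function} and the \emph{polymer measure} are
\[
Z_t=\DP\big[e^{\beta\om(V_{0,t})}\big],\qquad
\dd\DP_t^{\beta,\om}=Z_t^{-1}e^{\beta\om(V_{0,t})}\,\dd\DP .
\]
We set $\lambda=e^\beta-1$. The model is due to Comets and Yoshida \cite{CY05}, who showed that $t^{-1}\ln Z_t$ converges to a deterministic \emph{free energy} $p=p(\beta,\nu,r)$. Localization of the path is studied in \cite{CY13}, and \cite{CC} is a survey.

With $\rho(t,x)$ the heat kernel and $\DP_{s,x}^{t,y}$ the law of the Brownian bridge, we normalize the \emph{point-to-point partition function} as
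\begin{equation}\label{eq:p2p}
Z(s,x;t,y)=\rho(t-s,y-x)\,e^{h(s,x;t,y)},\qquad
h(s,x;t,y)=\ln\DP_{s,x}^{t,y}\big[e^{\beta\om(V_{s,t})}\big]-p(t-s).
\end{equation}

\subsection{KPZ universality for polymers}

One expects $\ln Z_t$ to fluctuate on the scale $t^\chi$ and the path on the scale $t^\xi$, with $\chi=1/3$ and $\xi=2/3$. The estimates of \cite{CY04,CY05} amount to $1/8\le\chi\le1/2$ and $\xi\le3/4$. The precise prediction is Conjecture 1.1 of Cosco \cite{Cosco}; see also \cite{CC}.

\begin{conjecture}\label{conj}
Whenever $\beta\ne0$ and $\nu,r>0$, the variable $(\ln Z_t-pt)/(\sigma t^{1/3})$ converges in law to the GOE Tracy--Widom distribution, for some constant $\sigma=\sigma(\beta,\nu,r)$.
\end{conjecture}

Cosco proved the weak form of universality for this model. Following Alberts, Khanin and Quastel \cite{AKQ}, he let the parameters depend on $t$, with $\nu r^2\lambda^2$ of order $t^{-1/2}$, and obtained the stochastic heat equation in the limit. For lattice polymers, Tracy--Widom limits hold in part of the range where $\beta$ vanishes more slowly \cite{KQ,Ransford}. At fixed temperature they are known for solvable polymers \cite{ACQ,BCF}. The exponents are also known for classes of models with an explicit product invariant measure \cite{Sep,LNS,KSZ}. No exact formula or explicit invariant measure is known for the Poisson model.

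At zero temperature, preliminary preprints of December 2026 by Armstrong and by Bou-Rabee, Yang and Zhang report convergence to the directed landscape for planar first and last passage percolation, under assumptions on the weights. One of them also passes through a Brownian limit for increments. We know these works only from their description in \cite[Section 1]{KSZ}, and use nothing from them.

\subsection{Ideas of the proof}

The \textbf{main results of the paper} (Theorems \ref{th:GOE}--\ref{th:end}) establish Conjecture \ref{conj} and its point-to-point and endpoint counterparts. There are three steps.

First, we differentiate the free energy in the positions of the Poisson points and apply the Mecke formula. This gives a Stein identity. Its kernel $K$ is comparable to the time that two polymers spend within distance $r$ \emph{before they first meet}. This time is of order one, which yields the exponents. Integration by parts with cancellation after the first meeting is an idea of Gu and Quastel \cite{GQ}, who used it to reprove the invariance of Brownian motion for the KPZ equation. For white noise the time before the meeting contributes nothing. Here it carries the whole effect.

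Second, we show that the mean of $K$ converges and that $K$ decouples from macroscopic observables. The increments of the free energy are therefore asymptotically Brownian. The argument is a coupling over many scales around the meeting point. It is modelled on the coupling of arm events in percolation \cite{GPS} and on the use of independence across scales in \cite{GM}.

Third, we show that Brownian invariance and shear invariance determine how a Brownian bridge evolves over a short time. The computation is a Fourier version of the identity of Rains and of Emrah, Janjigian and Sepp\"al\"ainen \cite{Rains,EJS}. We then replace the polymer by the directed landscape, one thin time slab after another. Comparisons over short time steps also appear in \cite{QS,DZ}.

Section \ref{sec:results} states the results. Section \ref{sec:ibp} contains the integration by parts, and Section \ref{sec:bounds} the fluctuation bounds that follow from it. Section \ref{sec:K} studies $K$. The proofs of the main theorems are in Section \ref{sec:proofs}.

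\section{Main results}\label{sec:results}

Fix $\beta\in\R\setminus\{0\}$, $\nu>0$ and $r>0$. The three theorems involve one constant $\kappa=\kappa(\beta,\nu,r)\in(0,\infty)$, defined in Theorem \ref{th:K}. Let $\mathcal A_2$ be the Airy$_2$ process.

\begin{theorem}\label{th:GOE}
Let $\sigma=(\kappa^2/2)^{1/3}$. As $t\to\infty$,
\[
\frac{\ln Z_t-pt}{\sigma t^{1/3}}\cvlaw F_{\mathrm{GOE}},
\]
and all moments converge. In particular, $t^{-2/3}\operatorname{Var}(\ln Z_t)$ has a positive finite limit.
\end{theorem}

\begin{theorem}\label{th:Airy}
As $t\to\infty$, for the topology of locally uniform convergence in $x\in\R$,
\[
\frac{\ln Z\big(0,0;t,(4\kappa t^2)^{1/3}x\big)}{(2\kappa^2t)^{1/3}}\cvlaw\mathcal A_2(x)-x^2 .
\]
In particular, the point-to-point free energy has GUE Tracy--Widom fluctuations.
\end{theorem}

\begin{theorem}\label{th:end}
Under $\IP\DP_t^{\beta,\om}$, the variables $t^{-2/3}\sup_{s\le t}|B_s|$, $t\ge1$, are tight, and
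\[
(4\kappa t^2)^{-1/3}B_t\cvlaw\operatorname*{arg\,max}_{x\in\R}\big(\mathcal A_2(x)-x^2\big).
\]
\end{theorem}

\begin{remark}
The number $2\kappa$ is the large scale diffusivity of the free energy in the space variable (Proposition \ref{prop:BM}). It plays the role that $\nu r^2\lambda^2$ has in the intermediate disorder regime of \cite{Cosco}. Like $p$, it is not explicit.
\end{remark}

\begin{remark}
The polymer starts from a single point in all three theorems. We do not claim joint convergence over several starting points or several times.
\end{remark}

\section{Integration by parts in the Poisson environment}\label{sec:ibp}

Positive constants $c,C$ may depend on $\beta,\nu,r$ and change from line to line. A family of variables has an \emph{exponential tail} if each exceeds $u$ with probability at most $Ce^{-cu}$. We omit the times in \eqref{eq:p2p} when they are clear.

\subsection{Polymers with boundary data}\label{sec:basic}

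The polymer on $[0,\ell]$ with \emph{data} $(\mu,\mu')$ is obtained by weighting its two endpoints with the measures $\mu$ and $\mu'$. Its free energy is $H=\ln\iint\mu(\dd x)Z(x,y)\mu'(\dd y)$ and its law is $\DP^\om$. For point data we write $\DP^\om_{x,y}$. In Sections \ref{sec:ibp} and \ref{sec:bounds}, data have compact support.

\paragraph{Shear invariance.} For a function $a$ of time, let $\om^a$ be the image of $\om$ under $(s,z)\mapsto(s,z+a(s))$. It has the law of $\om$. If $a$ is affine, then
\begin{equation}\label{eq:shear}
h(s,x+a(s);t,y+a(t))(\om^a)=h(s,x;t,y)(\om).
\end{equation}
So $h(x,y)$ is stationary under all translations of $\R^2$. The model is also invariant under reflections of space and of time.

\paragraph{Exchange of paths.} Two paths may be exchanged after their first meeting without changing their total energy \cite{KM}. Hence, for $x<x'$ and $y<y'$,
\[
\Delta([x,x']\times[y,y']):=\ln\frac{Z(x,y)Z(x',y')}{Z(x,y')Z(x',y)}\ge0,
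\]
and $e^{-\Delta}$ is the probability that independent polymers $x\to y$ and $x'\to y'$ meet. The \emph{cross ratio} $\Delta$ is additive, so it increases with the rectangle. Polymers are stochastically increasing in their endpoints. These facts persist when all paths are constrained to the same intervals at some or all times.

Call $(\mu_1,\mu_2)$ \emph{ordered} if $\mu_1\otimes\mu_2-\mu_2\otimes\mu_1$ is non-negative on $\{x<y\}$. This is the case for $(\delta_{x_1},\delta_{x_2})$ with $x_1<x_2$, and when $\dd\mu_2/\dd\mu_1$ is non-decreasing. Take two independent polymers $X,Y$ with data $(\mu_1,\mu')$ and $(\mu_2,\mu')$. In their joint law, replace $\mu_1\otimes\mu_2$ by the above difference on $\{x<y\}$, keeping the normalization. The result is the \emph{pair measure} $Q$. It is dominated by the joint law, and equals it for point initial data.

Let $\tau$ be the first meeting time, and $\varrho_1,\varrho_2$ the densities of the two polymers at a time $s\in(0,\ell)$. By exchange,
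\begin{equation}\label{eq:KM}
Q(\tau>s,X_s\in\dd x,Y_s\in\dd y)=\big(\varrho_1(x)\varrho_2(y)-\varrho_1(y)\varrho_2(x)\big)\1_{x<y}\,\dd x\,\dd y .
\end{equation}
Thus $\varrho_2/\varrho_1$ is non-decreasing. Integrating over $x<z<y$, where $z$ is the point at which this ratio crosses $1$, gives
\begin{equation}\label{eq:TV}
\|\varrho_1-\varrho_2\|_{\mathrm{TV}}\le Q(\tau>s).
\end{equation}
For point initial data, exchange also gives $Q(\tau\le s)=2Q(X_s>Y_s)$.

\subsection{The identity}

Put $\psi(u)=\ln(1+\lambda u)$ and $\pi(s,z)=\DP^\om(|X_s-z|\le r/2)$. Adding a Poisson point at $(s,z)$ increases $H$ by $\psi(\pi(s,z))$. A prime on $\pi$ denotes the derivative in $z$.

\begin{proposition}\label{prop:ibp}
Let $H=(H_0,\dots,H_k)$ be free energies of polymers on $[0,\ell]$, possibly killed outside an interval. Let $a$ be Lipschitz and $\xi=\frac{\dd}{\dd\varepsilon}H_0(\om^{\varepsilon a})|_{\varepsilon=0}$. If $F$ is smooth, with derivatives of polynomial growth, then
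\begin{multline}\label{eq:ibp}
\IP[\xi F(H)]=-\nu\sum_{j}\IP\int_0^\ell a(s)\,\dd s\int_\R(\pi_0\pi_j'-\pi_j\pi_0')\,\dd z\\
\times\int_0^1\theta\,\psi'(\theta\pi_0)\,\psi'(\theta\pi_j)\,\partial_jF\big(H+\psi(\theta\pi)\big)\,\dd\theta,
\end{multline}
where $\psi$ acts on each coordinate. If polymers $0$ and $j$ have ordered initial data and the same terminal data, then for every bounded $G$,
\begin{equation}\label{eq:wronsk}
\int(\pi_0\pi_j'-\pi_j\pi_0')G\,\dd z=Q\big[G(X_s+\tfrac r2)+G(Y_s-\tfrac r2);\ \tau>s,\ Y_s-X_s\le r\big].
\end{equation}
\end{proposition}

\begin{proof}
The free energy is continuously differentiable in the positions of the points. Almost surely there are $O(R)$ points within distance $R$, while reaching that distance costs $e^{-cR^2}$. So the chain rule applies:
\[
\xi=\sum_{(s,z)\in\om}a(s)\,\partial_z\psi(\pi_0(s,z))(\om-\delta_{s,z}).
\]
Since $\int|\pi_0'|\dd z\le2$ and $H$ has all moments, the Mecke formula \cite[Theorem 4.1]{LP} gives $\IP[\xi F(H)]=\nu\,\IP\int a(s)\Gamma_s(1)\dd s$, where
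\[
\Gamma_s(\theta)=\int F\big(H+\psi(\theta\pi)\big)\,\partial_z\psi(\theta\pi_0)\,\dd z .
\]
We have $\Gamma_s(0)=0$. Differentiating in $\theta$ and integrating by parts in $z$,
\[
\Gamma_s'(\theta)=\sum_j\int\partial_jF\big(H+\psi(\theta\pi)\big)\,\theta\psi'(\theta\pi_0)\psi'(\theta\pi_j)\,(\pi_j\pi_0'-\pi_0\pi_j')\,\dd z .
\]
This proves \eqref{eq:ibp}. For \eqref{eq:wronsk}, insert $\pi'(z)=\varrho(z+r/2)-\varrho(z-r/2)$ and use \eqref{eq:KM}.
\end{proof}

For an ordered pair, let $\Theta_s(z)=\int_0^1\theta\psi'(\theta\pi_1(s,z))\psi'(\theta\pi_2(s,z))\dd\theta$, and define
\begin{align*}
\cO(J)&=\int_J\1\{\tau>s,\ Y_s-X_s\le r\}\,\dd s,\qquad\cO=\cO([0,\ell]),\\
K&=\nu\int_0^\ell\big(\Theta_s(X_s+\tfrac r2)+\Theta_s(Y_s-\tfrac r2)\big)\,\cO(\dd s).
\end{align*}
Because $\beta\ne0$, we have $c\le\psi'(u)\psi'(v)\le C$ for $u,v\in[0,1]$. Hence $c\,\cO\le K\le C\cO$.

\subsection{The time spent nearby before meeting}

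\begin{lemma}\label{lem:free}
Let $X,Y$ be independent Brownian motions on $[0,4]$, started from $x<y$ and reweighted by the same terminal measure. Let $m$ be the density of $\tau$, and $n(u)$ the probability that $\tau>u$ and $Y_u-X_u\le r$. Then $c\,m(u)\le n(u)\le C\,m(v)$ for $u\in[1,2]$ and $v\in[3,4)$.
\end{lemma}

\begin{proof}
Let $G_v$ be the terminal measure evolved by the heat flow back to time $v$. Let $k_v$ be the density of $(X_v+Y_v)/2$ before reweighting, and
\[
\Gamma_v(d)=\int k_v(z)\,G_v(z-d/2)\,G_v(z+d/2)\,\dd z .
\]
Up to time $v$, the process $Y-X$ is a Brownian motion of variance $2$ reweighted by $\Gamma_v(Y_v-X_v)$, with a normalization that does not depend on $v$. We have
\[
e^{-d^2/(4(4-v))}\le\Gamma_v(d)/\Gamma_v(0)\le e^{d^2/(4v)}.
\]
The lower bound holds because $\ln G_v(z)+z^2/(2(4-v))$ is convex. The upper bound is Cauchy--Schwarz, since $k_v(z)^2=e^{d^2/(2v)}k_v(z-d/2)k_v(z+d/2)$.

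Let $d_0=y-x$. Before reweighting, $\tau$ has density $m_0(u)=d_0\rho(2u,d_0)/u$. For $0<d\le r$, the killed kernel satisfies
\[
c\,d\,m_0(u)\le\rho(2u,d-d_0)-\rho(2u,d+d_0)\le C\,m_0(v).
\]
Up to the normalization, $m(u)=m_0(u)\Gamma_u(0)$, which gives the first inequality. For the second, compute $n(u)$ with the weight $\Gamma_v$. Started from $d\le r$ at time $u$, the variable $e^{(Y_v-X_v)^2/(4v)}$ has bounded mean, because $v-u\le3v/4$.
\end{proof}

\begin{lemma}\label{lem:occ}
Consider an ordered pair, and let $J_u=[u,u+1]$ with $1\le u\le\ell-3$.
\begin{enumerate}
\item[(i)] $\IP Q(\tau\in J_u)\le C\,\IP Q[\cO(J_u)]$.
\item[(ii)] $\IP\big[Q[\cO(J_u)]/Q(\tau\le u+3)\big]\le C$.
\item[(iii)] For point initial data, $\cO$ has an exponential tail under $\IP Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
A superscript $0$ will mean that the points with times in $[u-1,u+3]$ are deleted. With $V=V_{u-1,u+3}$,
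\begin{equation}\label{eq:delete}
\frac{\dd Q}{\dd Q^0}=\frac{e^{\beta\om(V(X))}\,e^{\beta\om(V(Y))}}{\DP_1^0[e^{\beta\om(V)}]\;\DP_2^0[e^{\beta\om(V)}]} .
\end{equation}
Condition on the other points. Each of the four factors has bounded moments of every positive and negative order, uniformly in the paths. By Jensen's inequality, so does $Q[G]/Q^0[G]$ for any functional $G\ge0$ of the paths.

Lemma \ref{lem:free} applies to $Q^0$, given the paths up to time $u-1$. This proves (i) and (ii). It also shows that $\IP Q[G\,\cO(J_u)]\le C\,\IP Q[G;\tau\in J_{u+2}]$ when $G\ge0$ depends on the paths up to time $u-1$. Summing over $u$, the mean of $\cO([s,\ell])$ under $\IP Q$, given the paths up to time $s$, is at most $C$. Iterating this bound gives $\IP Q[\cO^k]\le k!\,C^k$.
\end{proof}

\section{Fluctuation bounds}\label{sec:bounds}

\subsection{Increments of the free energy}

\begin{lemma}\label{lem:inc}
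For $\ell,w\ge1$, the oscillation of $h(0,x;\ell,y)$ over $|x|,|y|\le w$, divided by $\sqrt w$, has an exponential tail.
\end{lemma}

\begin{proof}
Fix $y$ and take $a(s)=1-s/\ell$. By \eqref{eq:shear}, $\xi=-\partial_xh(x,y)$ for the polymer from $x$ to $y$. Let $D=h(w,y)-h(0,y)$. Proposition \ref{prop:ibp}, Lemma \ref{lem:occ}(iii) and H\"older's inequality give
\[
\IP[D^{2k}]=\int_0^w\IP\big[\partial_xh(x,y)\,D^{2k-1}\big]\dd x\le Ck^2w\big(\|D\|_{2k}+2|\beta|\big)^{2k-2}.
\]
Hence $\|D\|_{2k}\le Ck\sqrt w$.

Next consider $|x|\le1$. Let $\zeta(z)=\ln\DP_{0,0}^{1,z}[e^{|\beta|\om(V')}]$, where $V'$ is the tube of width $r+2$. Then $Z(x,y)$ lies between the two functions
\[
Z^\pm(x)=e^{-p}\int\rho(1,z-x)\,e^{\pm\zeta(z)}Z(1,z;\ell,y)\,\dd z .
\]
Both $\ln Z^\pm(x)+x^2/2$ are convex. At $x=-1,0,1$ their difference has an exponential tail, by Jensen's inequality and the independence of $\zeta$ from the environment after time $1$. A convex function on $[-1,1]$ is controlled by its values at these three points. So the oscillation of $h(\cdot,y)$ on $[-1,1]$ has an exponential tail.

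Dyadic chaining from scale $1$ to scale $w$ now bounds the oscillation in $x$, and time reflection bounds it in $y$. Finally $\ln Z(x,y)-\ln Z(0,y)$ is monotone in $y$, so it is enough to control it at $y=\pm w$.
\end{proof}

\subsection{The exponents}

Let $J$ be a time interval of length $\ell\ge1$, and let $z\in\R$. Write
$\langle x,y\rangle=\big(\ell^{-2/3}(|x-z|+|y-z|)\big)^{1/4}$.
Let $\mathrm{dev}$ be the largest distance between a path and the segment joining its endpoints. For a small constant $c_0$, define $\Xi(J,z)$ as the infimum of the $u\ge1$ such that, for all $x,y$,
\begin{gather}
|h(x,y)|\le\ell^{1/3}\big(u^{3/2}+\langle x,y\rangle\big),\label{eq:Xi1}\\
\DP^\om_{x,y}\big(\mathrm{dev}>v\ell^{2/3}\big)\le e^{-c_0v^2\ell^{1/3}}\quad\text{for }v\ge u+\langle x,y\rangle.\label{eq:Xi2}
\end{gather}

\begin{proposition}\label{prop:Xi}
The variables $\Xi(J,z)$ have an exponential tail.
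\end{proposition}

\begin{proof}
Take $J=[0,\ell]$ and $z=0$. We first treat $x=y=0$.

\emph{One time.} Let $1\le s\le\ell-1$ and $v=s(\ell-s)/\ell$. The density of $X_s$ at $x$ is proportional to
$\exp\big(-x^2/(2v)+h(0,0;s,x)+h(s,x;\ell,0)\big)$.
Apply Lemma \ref{lem:inc} on dyadic multiples of $v^{2/3}$. We obtain a variable $\Xi_s$ with an exponential tail such that
\begin{equation}\label{eq:onetime}
\DP_{0,0}^\om\big(|X_s|>uv^{2/3}\big)\le e^{-cu^2v^{1/3}}\quad\text{for }u\ge\Xi_s .
\end{equation}

\emph{All times.} Fix a large $u$. Bisect $[0,\ell]$ repeatedly, until the pieces have length in $[1,2)$. At level $i$, consider all pieces, and all endpoints in $(2^{-i}\ell)^{2/3}\Z$ of size at most $2u\ell^{2/3}$. Require the variable in \eqref{eq:onetime} for the midpoint to be at most $cu2^{i/3}$. This fails with probability at most $\sum_iCu^28^ie^{-cu2^{i/3}}\le Ce^{-cu}$.

Otherwise, by monotonicity in the endpoints, a midpoint displacement larger than $cu2^{-i/3}\ell^{2/3}$ first occurs at level $i$ with polymer probability at most $2^{i+1}\exp(-cu^22^{i/3}\ell^{1/3})$. On the last pieces, compare the averaged law with a Brownian bridge as in \eqref{eq:delete}, and use Markov's inequality. Summing over levels and over dyadic $u$ proves \eqref{eq:Xi2} at $x=y=0$.

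\emph{Concentration.} Let $x=4u\ell^{2/3}$. Outside probability $Ce^{-cu}$, restricting to $\mathrm{dev}\le u\ell^{2/3}$ changes $h(0,0)$ and $h(x,x)$ by at most $\ln2$. The restricted variables are independent and have the same law. By Lemma \ref{lem:inc}, they differ by at most $u^{3/2}\ell^{1/3}$, again outside probability $Ce^{-cu}$. So $h(0,0)$ satisfies a bound of the same form around its median, and therefore around its mean $m(\ell)$.

Lemma \ref{lem:inc} and monotonicity extend these estimates to a square of side $\ell^{2/3}$. Shear invariance and a union bound over squares then give the proposition, with $h-m(\ell)$ in place of $h$.

\emph{The mean.} Composing two slabs now gives $|m(2\ell)-2m(\ell)|\le C\ell^{1/3}$. Integrating over the endpoint shows that $\ell^{-1/3}(\ln Z_\ell-p\ell-m(\ell))$ is tight, so $m(\ell)/\ell\to0$. Summing over doublings yields $|m(\ell)|\le C\ell^{1/3}$.
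\end{proof}

\subsection{Coalescence}

\begin{lemma}\label{lem:coal}
Let $\ell\ge4$ and $1\le A\le\ell^{1/3}$. Let $(\mu_1,\mu_2)$ be ordered and supported in $[-A\ell^{2/3},A\ell^{2/3}]$. Let the common endpoint $y$ be uniform on a subinterval $J$ of length at least $\ell^{2/3}$. Averaging also over $y$, for $1\le s\le\ell/2$,
\[
\IP Q(\tau>s)\le C\,\frac\ell s\,\sqrt\alpha,\qquad
\alpha=A^2\ell^{-1/3}\,\Big\|\sup_{y\in J}|H_2-H_1|\Big\|_2 .
\]
In particular, for two starting points at distance $w\in[1,\ell^{2/3}]$ and any endpoint,
\begin{equation}\label{eq:coal}
\IP Q(\tau>\ell/2)\le C\big(w\ell^{-2/3}\big)^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Assume $\alpha\le1$. Use Proposition \ref{prop:ibp} for the first polymer, with $a(s)=s/\ell$ and $F=H_2-H_1$. Here $\xi=-\partial_yH_1-\DP_1^\om[y-X_0]/\ell$. Since $F$ is monotone in $y$, integration by parts gives
\[
\Big|\int_J\xi F\,\dd y\Big|\le C\big(\operatorname{osc}_JH_1+A^2\ell^{1/3}\big)\sup_J|F| .
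\]
The increments of $H_1$ lie between those for the two extreme starting points, so $\|\operatorname{osc}_JH_1\|_2\le CA^2\ell^{1/3}$. Therefore $\IP Q\big[\int(u/\ell)\,\cO(\dd u)\big]\le C\alpha$. Lemma \ref{lem:occ}(i) then gives $\IP Q(s<\tau\le\ell-2)\le C\alpha\ell/s$.

It remains to treat $\tau>\ell-2$. Let $d=Y_{\ell-3}-X_{\ell-3}$. By monotonicity and \eqref{eq:onetime}, $\IP Q(d>R)\le C/R$. Delete the points after time $\ell-3$. Given $\tau>\ell-2$, the difference $Y-X$ read backwards from $\tau$ is then a three-dimensional Bessel bridge from $0$ to $d$, of duration in $[1,3]$. It spends a mean time at least $c/(1+d)$ below $r$. By \eqref{eq:delete}, $\IP Q(\tau>\ell-2)\le CR\alpha+C/R$. Take $R=\alpha^{-1/2}$.

For point data, the law of $\tau$ does not depend on $y$, and $\alpha\le C\ell^{-1/3}\sqrt w$ by Lemma \ref{lem:inc}.
\end{proof}

\subsection{Subsequential limits}\label{sec:sub}

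By Lemma \ref{lem:inc} and Proposition \ref{prop:Xi}, the functions
\[
S_t(x,y)=t^{-1/3}\ln Z(0,t^{2/3}x;t,t^{2/3}y)
\]
are tight for locally uniform convergence as $t\to\infty$. Let $\mathfrak S$ be the set of their subsequential limits in law. Write
\[
\widehat S(x,y)=S(x,y)+\tfrac12(x-y)^2,\qquad
S\circ S'(x,y)=\max_z\big(S(x,z)+S'(z,y)\big),
\]
and define $f\circ S$ in the same way for a function $f$ of one variable. Put $S^{(N)}(x,y)=N^{-1/3}S(N^{2/3}x,N^{2/3}y)$. By \eqref{eq:Xi1} and Laplace's method, if $S_{t/N}\to S$ along a sequence, then along that sequence
\begin{equation}\label{eq:compose}
S_t\cvlaw S_1^{(N)}\circ\dots\circ S_N^{(N)},
\end{equation}
where the factors are built from independent copies of $S$.

\begin{lemma}\label{lem:two}
There are $\epsilon_0\in(0,1/2)$ and $c>0$ such that, for large $\ell$:
\begin{enumerate}
\item[(i)] a square of side $3\epsilon_0\ell^{2/3}$ has $\Delta\le1/2$ with probability at least $0.99$;
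\item[(ii)] $\IP\big(h(0,0;\ell,0)\ge c\ell^{1/3}\big)\ge c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The densities at time $\ell/2$ of the four corner polymers satisfy $\varrho_{11}\varrho_{22}=e^{-\Delta}\varrho_{12}\varrho_{21}$. By \eqref{eq:TV}, \eqref{eq:coal} and time reflection, they are within $0.01$ of each other in total variation with probability at least $0.99$, if $\epsilon_0$ is small. There is then a point where both $\varrho_{11}/\varrho_{21}$ and $\varrho_{22}/\varrho_{12}$ exceed $e^{-1/4}$.

(ii) Let $w=\varepsilon\ell^{2/3}$, with $\varepsilon$ small. Proposition \ref{prop:ibp} bounds $\IP[(h(w,0)-h(0,0))^2]$ from below by $c\int_0^w\IP Q_x[\cO([0,\ell/2+1])]\dd x$, where $Q_x$ has starting points $0$ and $x$. For $x\ge w/2$ we have $\IP Q_x(1\le\tau\le\ell/2)\ge1/2$, by \eqref{eq:onetime} and \eqref{eq:coal}. So this second moment is at least $cw$, by Lemma \ref{lem:occ}(i). Hence $\IP(\widehat S(0,0)=0)<1$ for every $S\in\mathfrak S$.

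If (ii) fails, some $S\in\mathfrak S$ has $\widehat S\le0$ everywhere. Compose $k$ independent copies. By \eqref{eq:compose} and \eqref{eq:Xi1}, with probability at least $1/2$ there are $x_0=0,x_1,\dots,x_k=0$ with
\[
\sum_{i}\Big(\tfrac12(x_i-x_{i-1})^2-\widehat S_i(x_{i-1},x_i)\Big)\le Ck^{1/3}.
\]
All terms are non-negative. So $|x_i|\le k$, and some block of $\lfloor k^{1/4}\rfloor$ steps contributes at most $Ck^{-5/12}$. In this block the $x_i$ stay in an interval of length $Ck^{-1/12}$, and each $\widehat S_i$ exceeds $-Ck^{-5/12}$ somewhere on the corresponding square. For a given block and interval this has probability at most $e^{-ck^{1/4}}$. Polynomially many choices cover all cases, which is a contradiction for large $k$.
\end{proof}

\section{Asymptotic study of the kernel}\label{sec:K}

\subsection{Statement and notation}

Fix a small absolute constant $\delta>0$, and let $T_0$ be large. A \emph{trial} consists of numbers
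\[
T\in[T_0,T_0^{1+\delta}],\qquad w\in[T^{2/3-\delta},T^{2/3-\delta/2}],
\]
and of the polymers $X,Y$ from $(0,x_1)$ and $(0,x_2)$ to $(T,x_3)$, where $x_2=x_1+w$. We take $x_1$ and $x_3$ independent and uniform on $[0,T^{2/3}]$. By shear invariance, this does not affect the law of $K$. Let $\BP$ be the joint law of the endpoints, the environment and the paths. A quantity is \emph{negligible} if it is $O(T^{-k})$ for every $k$.

\begin{theorem}\label{th:K}
As $T\to\infty$, $\BP[K]$ converges to a constant $\kappa\in(0,\infty)$, uniformly in $w$. Moreover, let $G$ be a function of the endpoints and of $\om$, with $|G|\le1$. Suppose that resampling $\om$ in any one time interval with integer endpoints and length at most $9T^{1-3\delta}$ changes $G$ by $o(1)$, uniformly, outside an event of negligible probability. Then $\BP[(K-\kappa)G]\to0$.
\end{theorem}

We shall reveal the environment from the outside towards the meeting time. At most scales there is then a chance that the environment forces both paths through a standard pattern, after which $K$ forgets everything outside. The meeting event can be very unlikely given the outside. So we need an upper bound for it and a lower bound for the pattern that contain the same small factors.

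Let $\Omega_0$ be the following event. For all $s<t$ in $(\Z\cap[0,T-1])\cup\{T\}$ and all $|x|,|y|\le3T$,
\begin{equation}\label{eq:Omega}
|h(s,x;t,y)|\le(t-s)^{1/3}\ln^3T,\qquad
\DP^\om_{x,y}\big(\mathrm{dev}>(t-s)^{2/3}\ln^2T\big)\le e^{-\ln^2T},
\end{equation}
and $h$ varies by at most $\ln^2T$ on unit squares. By Section \ref{sec:bounds}, $\IP(\Omega_0^c)$ is negligible.

Compare mean velocities along nested intervals of doubling length. Outside a negligible event, each path moves by at most $C(t-s)^{2/3}\ln^2T$ during each such $[s,t]$. Together with \eqref{eq:coal}, this shows that with probability at least $1-T^{-c}$,
\begin{equation}\label{eq:bulk}
T^{1-2\delta}\le\tau\le T/2,\qquad\sup|X|,\ \sup|Y|\le T^{2/3+\delta}.
\end{equation}

The \emph{scales} are the integers $j\in[j_0,j_1]$ such that $T_0^{1-4\delta}\le3^j\le T_0^{1-3\delta}$. Their number $n$ is of order $\ln T$. Let $I_j$ be the interval of length $9\cdot3^j$, with endpoints in $3^{j+1}\Z$, whose middle third contains $\tau$. Let $\cG_j$ be generated by the endpoints, by $I_j$, and by the environment at times outside $I_j$. These $\sigma$-fields increase as $j$ decreases. Let $\IP_I$ denote averaging over the environment at times in $I$. On $\{I_j=I\}$,
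\begin{equation}\label{eq:cond}
\BP[\,\cdot\mid\cG_j]=\IP_IQ[\,\cdot\,;I_j=I]\,/\,\IP_IQ(I_j=I).
\end{equation}

\paragraph{Rescaled units.} Fix a scale $j$ and put $\ell=3^j$. Fix a possible value $I$ of $I_j$ and a centre $z\in\ell^{2/3}\Z$. We only consider pairs $(I,z)$ compatible with \eqref{eq:bulk}, and there are $T^{O(\delta)}$ of them. We measure time in units of $\ell$, so that $I=[0,9]$. We measure space from $z$ in units of $\ell^{2/3}$.

The \emph{weight} of a set of paths is $\ell^{-1/3}$ times the logarithm of its contribution to the partition function. Factors polynomial in $T$ change weights by $o(1)$. Cross ratios, $\cO$ and $K$ are not rescaled.

The environment outside $I$ gives the two polymers initial data $e^{\ell^{1/3}f_k(x)}\dd x$, $k=1,2$, and terminal data $e^{\ell^{1/3}g(x)}\dd x$. Let $\epsilon>0$ be a small constant, chosen in Step 1 of Lemma \ref{lem:renew}. Add constants to these functions so that
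\begin{equation}\label{eq:norm}
\int e^{\ell^{1/3}(f(x)-\epsilon x^2)}\dd x=1\qquad\text{for }f\in\{f_1,f_2,g\}.
\end{equation}
Let $\cW_k(\cC)$ be the weight of a set $\cC$ of paths on $I$, for the data $(f_k,g)$. Given a constant $A$, the scale $j$ is \emph{regular at $z$} if:
\begin{enumerate}
\item[(a)] $X$ and $Y$ stay in $[-A,A]$ during $I_j$;
\item[(b)] $f_1(x),f_2(x),g(x)\ge-A-\epsilon x^2$ for all $x$;
\item[(c)] $|\cW_k(\text{all paths})|\le A$ for $k=1,2$.
\end{enumerate}
It is \emph{regular} if this holds at some centre $z$.

\subsection{Most scales are regular}

\begin{lemma}\label{lem:reg}
If $A$ is large enough, at least $2n/3$ scales are regular, with probability at least $1-T^{-c}$.
\end{lemma}

\begin{proof}
Choose a constant $k$ with $3^{-k}$ much smaller than $\epsilon$, and let $j_2=j_1+k+1$. Write $I_i=[s_i,t_i]$ for $j_0\le i\le j_2$. These \emph{cut times} divide $I_{j_2}$ into pieces. The pieces adjacent to $s_i$ or $t_i$ have length comparable to $3^i$. Let $z_0$ be the integer nearest to $X_\tau$, in the original units.

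Fix one of the at most $T^2$ possibilities for $(I_{j_0},z_0)$. Let $\Xi_i$ be the largest $\Xi(J,z_0)$, where $J$ is a piece adjacent to $s_i$ or $t_i$, or the union of the two pieces adjacent to one of them. The $\Xi_i$ of a given parity are independent. By Proposition \ref{prop:Xi}, $\sum_i\Xi_i\le Cn$ outside probability $T^{-3}$. We may therefore assume this bound for all possibilities at once.

Let $u_i=3^{-2i/3}\max(|X_{s_i}-z_0|,|X_{t_i}-z_0|)$, with $u_{j_0-1}=u_{j_0}$. Let $e_i=\Xi_i+(u_{i-1}+u_{i+1})^{1/4}$. By \eqref{eq:Xi2}, outside a negligible event, the mean velocities of $X$ on the two pieces adjacent to $s_i$ differ by at most $C3^{-i/3}e_i$. The same holds at $t_i$. Sum these differences from the outermost pieces inwards, and then the displacements from the innermost piece outwards. The bound preceding \eqref{eq:bulk} controls the extreme pieces. We get
\[
u_j\le C\sum_i3^{-|i-j|/4}e_i+Cn^2\big(3^{-(j-j_0)/4}+3^{-(j_2-j)/4}\big).
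\]
Hence $\sum u_j^{1/2}\le Cn+C\sum u_j^{1/8}$, and so $\sum u_j^{1/2}\le Cn$. It follows that
\[
\Lambda_j=\sum_{i\le j+k}3^{-(j-i)/6}\big(\Xi_i^{3/2}+u_i^2\big)\quad\text{satisfies}\quad\sum_j\Lambda_j^{1/4}\le Cn .
\]
Do the same for $Y$. For at least $2n/3$ scales, $\Lambda_j$ is then bounded by a constant for both paths. Fix such a scale, and use its rescaled units with the centre nearest to $z_0$. Property (a) follows from \eqref{eq:Xi2} on each piece.

Let $F(t)$ be $\ell^{-1/3}\ln Z$ from $(0,x_1)$ to the position of $X$ at time $t$. Outside probability $T^{-5}$, for all integer times $s<t$, the conditional density of $X_s$ given $X_t$ is at least $T^{-10}$ at the sampled point. So, up to $o(1/n)$, the increase of $F$ over a piece is at most the point-to-point weight across it. By \eqref{eq:Xi1},
\begin{equation}\label{eq:Fup}
F(t_{j+k})\le F(s_{j+k})+O(1).
\end{equation}
Conversely, keep only the paths that pass within one original unit of a straight segment at the cut times. For cut times $s<t$ in $I_{j+k}$, \eqref{eq:Xi1} gives
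\[
\ell^{-1/3}\ln Z(s,x;t,y)\ge-\frac{(x-y)^2}{t-s}-C\big(1+|x|^{1/4}+|y|^{1/4}\big).
\]
Use this on $[s_{j+k},s_j]$, together with the bound on unit squares in $\Omega_0$. Before normalization, we find $f_1(x)\ge F(s_{j+k})-\epsilon x^2-O(1)$. Use it on $[s_j,t_{j+k}]$. The constant subtracted from $f_1$ in \eqref{eq:norm} is then at most $F(t_{j+k})+O(1)$. By \eqref{eq:Fup}, this constant, $F(s_{j+k})$ and $F(t_{j+k})$ all agree up to $O(1)$. This proves (b) for $f_1$.

The same argument applies to $f_2$ and, with time reversed, to $g$. The total free energy is, up to $o(1)$, the sum of $F(t_{j+k})$ and its time-reversed analogue. This gives (c).
\end{proof}

\subsection{An upper bound for the meeting probability}

The function $\phi=f_2-f_1$ is non-decreasing. Define
\[
b=\phi(A)-\phi(-A),\qquad
q=\IP_I\big(\cW_k(\text{paths avoiding }[-4A,4A])\le A\text{ for }k=1,2\big).
\]
These are the two small factors mentioned above. We shall not need lower bounds on them.

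\begin{lemma}\label{lem:upper}
Up to a negligible term, $\IP_IQ(I_j=I,\ j\text{ is regular at }z)\le Cbq$.
\end{lemma}

\begin{proof}
Restrict the data to $[-A,A]$, and kill the paths outside $[-N,N]$, where $N\in[2A,3A]$. Let $\cW_k^N$ be the resulting weights and $Q^N$ the pair measure. Let $a$ be piecewise linear, equal to $0$ at times $0$ and $9$, and to $1$ on $[2,7]$. Let $\xi$ be the derivative of $\cW_1^N(\om^{\varepsilon a})$ at $\varepsilon=0$.

Shift the paths along with the environment. The walls move by at most $|\varepsilon|$, and the Cameron--Martin factor changes the weight by $O(\varepsilon)$. So $|\xi|\le2\partial_N\cW_1^N+C$ for almost every $N$. Let $\vartheta=1/\cosh$. Since $\cW_1^N$ increases with $N$ and $\vartheta$ is integrable, $\int_{2A}^{3A}|\xi|\vartheta(\cW_1^N)\dd N\le C$. Fix $N$ such that $\IP_I[|\xi|\vartheta(\cW_1^N)]\le C$.

Apply Proposition \ref{prop:ibp} to $F=\vartheta(\cW_1^N)(\cW_2^N-\cW_1^N-\phi(0))$. Only the derivative in the second free energy contributes, and the powers of $\ell$ cancel. As $|F|\le b\,\vartheta(\cW_1^N)$,
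\[
\IP_I\big[\vartheta(\cW_1^N)\,Q^N[\cO([3,6])]\big]\le Cb .
\]
The proof of Lemma \ref{lem:occ}(i) still applies. Indeed $\ln\vartheta$ is Lipschitz, so the change of $\vartheta(\cW_1^N)$ in \eqref{eq:delete} is one more factor with bounded moments. Also, on (a), the paths lie in $[-A,A]$ at both ends of the deleted slab, so the free bridges hit the walls with negligible probability. Thus, up to a negligible term,
\begin{equation}\label{eq:wegner}
\IP_I\big[\vartheta(\cW_1^N)\,Q^N(\tau\in[3,6],\text{(a)})\big]\le Cb .
\end{equation}

By \eqref{eq:KM}, $Q(I_j=I,\text{(a)})$ equals $Q^N(\tau\in[3,6],\text{(a)})$ times the two ratios of restricted to full partition functions. On (c), the first ratio is at most $C\vartheta(\cW_1^N)$, and the event defining $q$ occurs. That event is independent of the variables in \eqref{eq:wegner}.
\end{proof}

\subsection{Gates}

We now build thin slabs that force paths through prescribed windows. For a small constant $c_1$, chosen last, set
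\[
M=\lfloor(\ln n)^{c_1}\rfloor,\qquad L=M^2,\qquad j'=j-\lfloor\sqrt n\rfloor,\qquad U_x=[x-\epsilon_0,x+\epsilon_0].
\]
Let $\vs$ be the power of $3$ in $(M^{-300}/3,M^{-300}]$, and let $\chi(u)=\max(0,\min(u,1))$.

The \emph{skeleton} of a path is the list of its positions at the original times $3^{j'}\Z$. We discard skeletons that leave $[-T,T]$ in the original units; on $\Omega_0$ they have negligible probability. A path is \emph{confined} to an interval if its skeleton lies in the interval and the whole path stays within rescaled distance $1/n$ of it. The weight of such paths depends only on the nearby environment. On $\Omega_0$, the second condition removes a negligible fraction of the paths with a given skeleton. So \eqref{eq:Omega} has the following consequence.

\begin{quote}
\textbf{Stability.} Resample $\om$ in a possible value of $I_{j'}$, and suppose that $\Omega_0$ holds before and after. Then the weight of any set defined by skeleton conditions and confinement changes by at most $3^{-\sqrt n/4}$.
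\end{quote}

\begin{lemma}\label{lem:gate}
There are a number $\sH\ge M^7-1$ and a function $\gamma_0\in[0,1]$ of the environment in $[0,\vs]\times[-2,2]$, with $\IP[\gamma_0]\ge e^{-M^C}$, that have the following properties. The function $\gamma_0$ is Lipschitz in two weights of the above kind. Let $\mathcal X$ be $\{0\}$ or $\{-L,L\}$, and tilt $\IP$ by the product of the translates of $\gamma_0$ to the points of $\mathcal X$. Then with probability at least $1-e^{-M^c}$, across the slab $[0,\vs]$:
\begin{enumerate}
\item[(G1)] for $x\in\mathcal X$, the paths from $U_x$ to $U_x$, with Lebesgue data, have weight $\sH+O(1)$;
\item[(G2)] all other pairs $(x,y)$ satisfy $\ell^{-1/3}\ln Z(x,y)\le M^2+|x|^{1/4}+|y|^{1/4}-(x-y)^2$;
\item[(G3)] $\Xi([0,\vs],0)\le\vs^{-5/9}$.
\end{enumerate}
\end{lemma}

\begin{proof}
With Lebesgue data, let $\cW'$ be the weight of the paths confined to $[-\epsilon_0/4,\epsilon_0/4]$. Let $\cW''$ be that of the paths from $U_0$ to $U_0$ confined to $[-1,1]$. Put $\gamma'=\chi(\cW'-M^7)$.

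Cut $[0,\vs]$ into $k=\lceil M^{11}\vs^{-1/2}\rceil$ equal pieces. By Lemmas \ref{lem:two}(ii) and \ref{lem:inc} and Proposition \ref{prop:Xi}, with probability at least $c$ the confined paths in a given piece have weight at least $c(\vs/k)^{1/3}$. This holds uniformly over endpoints within one original unit of $0$. As $k^{2/3}\vs^{1/3}\ge M^{22/3}$, we get $\IP[\gamma']\ge e^{-Ck}$.

Tilt first by the translates of $\gamma'$. Since $\vs^{-5/9}\ge M^5k$, (G3) still has probability at least $1-e^{-M}$. In rescaled units, it bounds $h$ by $\vs^{-1/2}+|x|^{1/4}+|y|^{1/4}$. It also bounds the typical deviation of paths by $\vs^{1/9}+\vs^{1/2}(|x|+|y|)^{1/4}$.

If $|x-y|\ge\epsilon_0/4$, the cost $(x-y)^2/(2\vs)$ now gives (G2). For the other pairs in (G2), at least half of $Z(x,y)$ comes from paths that stay at distance $\epsilon_0/2$ from $\mathcal X$. Their contribution is independent of the tilt. By Proposition \ref{prop:Xi}, it obeys (G2) with probability at least $1-Ce^{-cM}$.

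On (G3), when $\gamma'>0$, we have $M^7\le\cW''\le2\vs^{-1/2}$. The functions $(1-|u-\sH|)_+$, $\sH\in\Z$, sum to one. So for some $\sH\ge M^7-1$, the function $\gamma_0=\gamma'(1-|\cW''-\sH|)_+$ satisfies $\IP[\gamma_0]\ge\vs\,\IP[\gamma']$. The additional tilt multiplies failure probabilities by at most $\vs^{-2}$, and it ensures (G1).
\end{proof}

\subsection{Renewal}

Let $\bar K=\min(K,M)$. By Lemma \ref{lem:occ}(iii), $\BP[K-\bar K]\le Ce^{-cM}$.

\begin{lemma}\label{lem:renew}
For each scale $j$ there is a number $k_j\in[0,M]$, depending on $T_0$ but not on the trial, with the following property. There are random variables $R\in[0,T]$ and $\mathcal E\ge0$, with $\BP[\mathcal E]\le T^{-c}$, such that:
\begin{enumerate}
\item[(i)] outside a negligible event, $R$ is within $1/n$ of a $\cG_{j'}$-measurable variable bounded by $M^C$;
\item[(ii)] $\big|\BP[R(\bar K-k_j)\mid\cG_j]\big|\le e^{-M^c}\,\BP[R\mid\cG_j]+\mathcal E$;
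\item[(iii)] $\BP(j\text{ is regular}\mid\cG_j)\le e^{M^C}\,\BP[R\mid\cG_j]+\mathcal E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $(I,z)$ and the environment outside $I$. We define a function $R_{I,z}$ of the environment. It is zero unless (b) holds and $bq>0$, which we now assume. An error is \emph{small} if its unconditional mean is $O(T^{-1/20})$. For $\delta$ small enough, small errors can be summed over $(I,z)$ and absorbed in $\mathcal E$ through \eqref{eq:cond}.

\paragraph{Step 1: the pattern.}
For $|y|\le y_0:=L/100$, consider the frame that moves by $y(s-2)_+$ at time $s$. The environment seen in this frame is again Poisson. By the Cameron--Martin formula, a path $X$ in this frame receives the boundary weight
\[
f_k(X_0)+yX_2+g(X_9+7y)-yX_9-\tfrac72y^2 .
\]
Until Step 3 we fix the environment seen in the frame, so that $y$ enters only through this expression. Write $\cW_k^y$ for the corresponding weights.

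Place gates in the slabs $[i,i+\vs]$, at $\pm L$ for $i=1,\dots,4$ and at $0$ for $i=5,\dots,8$. Let $\gamma$ be the product of the corresponding translates of $\gamma_0$. A path \emph{uses} a gate at $x$ if it is in $U_x$ at both ends of the slab. Define four sets of paths.
\begin{itemize}
\item $\cC_\pm$: paths confined to $[-M^3,M^3]$, with $\pm X_0\ge A$, that use the four gates at $\pm L$ and the four gates at $0$.
\item $\cC_\infty$: paths confined to one of the half-lines $\pm[M^3+3,\infty)$.
\item $\cC_0$: paths whose skeleton qualifies for none of these.
\end{itemize}
The \emph{box} is $I\times[-M^3-1,M^3+1]$. The weights of $\cC_\pm$ depend only on the environment in the box, and that of $\cC_\infty$ only on the environment outside it.

Let $\mathcal V$ be the event that (G1)--(G3) hold in the eight gate slabs and that $\Xi\le M$ in the nine remaining slabs. Then $\IP[\gamma;\mathcal V^c]\le e^{-M^c}\IP[\gamma]$. Put $D_k(y)=\cW_k^y(\cC_+)-\cW_k^y(\cC_-)$. We claim that on $\mathcal V$, for $k=1,2$ and $|y|\le y_0$,
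\begin{equation}\label{eq:pattern}
\cW_k^y(\cC_\pm)\ge8\sH-0.55L^2,\quad
\cW_k^y(\cC_0)\le8\sH-0.95L^2,\quad
D_k(-y_0)<0<D_k(y_0).
\end{equation}
To see this, bound the data from above by \eqref{eq:norm} and from below by (b). For paths within distance $3M^3$ of the origin, the errors in \eqref{eq:Xi1} and (G2) are $o(L^2)$.

Paths in $\cC_\pm$ collect $8\sH$ and pay $(1/2+o(1))L^2$ to travel from $\pm L$ to $0$. The term $yX_2$ contributes $\pm yL+o(L^2)$. If $\epsilon$ is small, the first and last slabs together with the other boundary terms contribute at most $L^2/500$ in absolute value. This gives the first and third claims.

The set $\cC_0$ splits into three parts.
\begin{itemize}
\item Suppose $\sup|X|\in[u,2u]$, where either $u\ge3M^3$, or $u\ge M^3$ and the path uses eight gates. The path then travels a distance $u/2$. This costs $cu^2$, through the heat kernels or through \eqref{eq:Xi2}. The boundary terms give back at most $C\epsilon u^2+CLu$. We fix $\epsilon$ so small that the weight is at most $8\sH-cu^2$, and sum over dyadic $u$.
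\item The remaining paths that use fewer than eight gates have weight at most $7\sH+CM^6$.
\item The remaining paths that use eight gates either change sides between two gates, or violate the condition on $X_0$. They pay at least $(1/2-o(1))L^2$ more than the paths of $\cC_\pm$.
\end{itemize}
This proves \eqref{eq:pattern}.

\paragraph{Step 2: averaging over the frame.}
Let $E$ be the event that five kernels, confined to $[-M^3,M^3]$, have cross ratio at most $1$. They are those on $U_{\pm L}\times U_{\pm L}$ across $[1+\vs,2]$ and across $[2+\vs,3]$, and that on $U_0\times U_0$ across $[7+\vs,8]$.

On $E$, each of these kernels equals $Z(x,e)Z(e,x')/Z(e,e)$ up to a bounded factor, where $e$ is the left end of the window. Substitute these expressions. The partition function of $\cC_\pm$ becomes a product of four terms. The first involves $f_k$, the second involves $yX_2$, and the third involves neither. The fourth is the same for both signs. Thus
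\[
D_k(y)=d_k+\Psi(y)+d+O(\ell^{-1/3}),
\]
where $d$ depends on neither $k$ nor $y$. The derivative $\Psi'$ is a difference of two means of $X_2$, so $|\Psi'-2L|\le1$. Since $\phi$ is non-decreasing and $\pm X_0\ge A$ on $\cC_\pm$, we have $b':=d_2-d_1\ge b$. Changing variables to $\Psi(y)$ gives, on $E$,
\begin{equation}\label{eq:window}
\int_{-y_0}^{y_0}\frac b{b'}\,\Psi'(y)\,\1\{D_1(y)<0<D_2(y)\}\,\dd y\le b+O(\ell^{-1/3}).
\end{equation}
By \eqref{eq:pattern}, equality holds on $E\cap\mathcal V$. Note that $E$, $\Psi$ and $b'$ do not involve the environment at times in $(3,7)$.

\paragraph{Step 3: definition of $R$ and proof of (i).}
Put
\begin{align*}
\chi^y&=\prod_k\Big[\chi\big(8\sH-0.9L^2-\cW_k^y(\cC_0)\big)\prod_\pm\chi\big(\cW_k^y(\cC_\pm)-8\sH+0.6L^2\big)\Big],\\
\chi_\infty^y&=\prod_k\chi\big(A+1-\cW_k^y(\cC_\infty)\big),\qquad q^y=\IP_I[\chi_\infty^y].
\end{align*}
Paths of $\cC_\infty$ avoid $[-4A,4A]$ in the original frame, so $q^y\ge q$. Define
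\[
R^y=\gamma\,\1_E\;\frac b{b'}\Psi'(y)\;\frac q{q^y}\chi_\infty^y\;\chi^y,\qquad
R_{I,z}=\int_{-y_0}^{y_0}R^y\,\dd y,\qquad
R=\1_{4\le\tau\le6}\sum_zR_{I_j,z},
\]
where $R^y$ is evaluated in the environment seen from the frame $y$.

On $\Omega_0\cap\{R^y>0\}$, both polymers lie in $\cC_-\cup\cC_+$ except with negligible probability. In particular $X$ is near $\pm L$ at time $1$. So only $O(L)$ centres contribute to $R$, and $R\le M^C$. The event $\{4\le\tau\le6\}$ is $\cG_{j'}$-measurable, and on it $I_{j'}\subset(3,7)$. By stability, $R$ is then within $1/n$ of its average over the environment in $I_{j'}$, outside a negligible event. This proves (i).

\paragraph{Step 4: the paths forget the data.}
Let $X^\circ$ and $Y^\circ$ be independent polymers from the left ends of $U_{-L}$ and $U_L$ at time $2+\vs$ to the left end of $U_0$ at time $8$. Between these times, they obey the constraints of $\cC_-$ and $\cC_+$ respectively. Define $\tau$ and $\bar K$ for this pair from time $3.5$ onwards, using its own functions $\pi_k$. For $\sm\in\{1,\bar K\}$, let $\sm^\circ$ be the polymer expectation of $\sm\1_{4\le\tau\le6}$ for this pair. It is a function of the environment in the box alone. We claim that on $\{R^y>0\}$, up to errors that are small after integration in $y$,
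\begin{equation}\label{eq:forget}
Q[\sm;4\le\tau\le6]=\1\{D_1(y)<0<D_2(y)\}\,\sm^\circ .
\end{equation}

By Step 2, we may discard the $y$ for which $|D_1|$ or $|D_2|$ is at most $\ell^{-1/6}$. For the other $y$, the sign of $D_k$ determines the class of polymer $k$, up to negligible probability. If $X\in\cC_+$ and $Y\in\cC_-$, the paths have met before time $0$.

Suppose both are in the same class. Let $\mu_1,\mu_2$ be the measures at time $3$ produced by the paths that obey its constraints up to that time. They are ordered, and they depend only on the past. On $E$, the function $\ln(\dd\mu_2/\dd\mu_1)$ has oscillation at most $1$. After multiplying $\mu_2$ by a constant, we can apply Lemma \ref{lem:coal} from time $3$ to the uniform endpoint $x_3$, with $|H_2-H_1|\le1$. The contribution of $\{\tau\ge4\}$ has mean at most $T^{-1/6+O(\delta)}$, which is small.

Finally suppose $D_1<0<D_2$. Then $Q(\tau\le4)=2Q(X_4>Y_4)$ is negligible. By Lemma \ref{lem:occ}(ii), the part of $K$ collected before time $3.5$ is small. It remains to show that $X$ and $X^\circ$ are close in total variation on $[3.5,6]$, and likewise $Y$ and $Y^\circ$. This suffices because $\Theta$ is bounded below and Lipschitz in $(\pi_1,\pi_2)$.

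On $[3,7]$, the law of $X^\circ$ has density proportional to $e^{\varphi(X_3)+\varphi'(X_7)}$ with respect to that of $X$ given $\cC_-$. The functions $\varphi$ and $\varphi'$ are monotone, because $X^\circ$ starts and ends at the extreme points of windows. On $E$, their oscillations are at most $1$. The function $\varphi$ depends only on the past of time $3$. So Lemma \ref{lem:coal} and \eqref{eq:TV}, used as above, show that the tilt by $e^{\varphi(X_3)}$ has a small effect on the law of $X$ after time $3.5$. In reversed time, with the uniform starting point as endpoint, they show that the tilt by $e^{\varphi'(X_7)}$ has a small effect before time $6$.

Conditioning on $\cC_-$ changes these statements negligibly, since the tilts are bounded. By the Markov property, the density on $[3.5,6]$ is the normalized product of the two bounded densities just considered. This proves \eqref{eq:forget}.

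\paragraph{Step 5: proof of (ii) and (iii).}
Insert \eqref{eq:forget} in $\IP_I\big[R_{I,z}\,Q[\sm;4\le\tau\le6]\big]$. For each $y$, integrate over the environment seen in the frame $y$, whose law does not depend on $y$.

Condition on the environment in the box. Only $\chi_\infty^y$ and $\chi^y$ remain random. Both are decreasing in the other Poisson points if $\beta>0$, and both are increasing if $\beta<0$. By the Harris inequality \cite[Theorem 20.4]{LP} and \eqref{eq:pattern},
\[
q\,\IP_I(\mathcal V\mid\text{box})\le\IP_I\Big[\frac q{q^y}\chi_\infty^y\chi^y\,\Big|\,\text{box}\Big]\le q .
\]
Now integrate in $y$ with \eqref{eq:window}. Up to a small error,
\begin{equation}\label{eq:main}
\IP_I\big[R_{I,z}\,Q[\sm;4\le\tau\le6]\big]=bq\,\Big(\IP[\gamma\1_E\,\sm^\circ]+O\big(Me^{-M^c}\big)\IP[\gamma]\Big).
\end{equation}

We check that $\IP[\gamma\1_E\,1^\circ]\ge c\,\IP[\gamma]$. The tilt by $\gamma$ does not affect the slabs between the gates. On $\mathcal V$, confinement changes their cross ratios negligibly. So by Lemma \ref{lem:two}(i), with tilted probability at least $1/2$, the events $\mathcal V$ and $E$ hold and the kernel on $U_0\times U_0$ across $[5+\vs,6]$ has $\Delta\le1$. Then $X^\circ$ and $Y^\circ$ meet by time $6$ with probability at least $e^{-1}$. By \eqref{eq:Xi2}, they meet during $[3.5,4]$ with negligible probability.

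Set $k_j=\IP[\gamma\1_E\bar K^\circ]/\IP[\gamma\1_E1^\circ]$. It involves neither the data nor the trial. Summing \eqref{eq:main} over $z$ and using \eqref{eq:cond} gives (ii). Comparing \eqref{eq:main} for $\sm=1$ with Lemma \ref{lem:upper} gives (iii), because $\IP[\gamma]\ge e^{-M^C}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:K}}

Let $m_j=\BP[\bar K\mid\cG_j]$, which is a martingale as $j$ decreases. Lemma \ref{lem:renew}(ii) gives
\[
\big(|m_j-k_j|-e^{-M^c}\big)\,\BP[R\mid\cG_j]\le\big|\BP[R(\bar K-m_j)\mid\cG_j]\big|+\mathcal E .
\]
By (i), the right-hand side has mean at most $M^C(\|m_{j'}-m_j\|_2+1/n)$. By (iii),
\[
\BP\big[|m_j-k_j|;\ j\text{ is regular}\big]\le e^{-M^c}+e^{M^C}\big(\|m_{j'}-m_j\|_2+1/n\big).
\]
Orthogonality of increments gives $\sum_j\|m_{j'}-m_j\|_2^2\le M^2\sqrt n$. Choose $c_1$ so small that $e^{M^C}\le n^{1/8}$. The average of the last display over the $n$ scales is then at most $\eta:=2e^{-M^c}$.

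Run two independent trials, with possibly different parameters, and let $m_j,\tilde m_j$ be their martingales. By Lemma \ref{lem:reg}, at least $n/3$ scales are regular for both, outside probability $2T_0^{-c}$. Since $k_j$ is common to both trials, $\min_j|m_j-\tilde m_j|\le\sqrt\eta$ outside probability $C\sqrt\eta$. Stop the martingale $m_j-\tilde m_j$ at the first such scale. We obtain
\begin{equation}\label{eq:cauchy}
\|m_{j_1}-\tilde m_{j_1}\|_1\le CM\sqrt\eta\le\exp\big(-(\ln\ln T_0)^c\big).
\end{equation}

So the values of $\BP[K]$ in any two trials differ by at most $C\exp(-(\ln\ln T_0)^c)$. These errors are summable along $T_0=\exp((1+\delta)^k)$, $k\ge1$. Hence $\BP[K]$ has a finite limit $\kappa$. It is positive by Lemma \ref{lem:occ}(i) and \eqref{eq:bulk}.

Now take $T_0=T$ and two copies of the same trial. Then \eqref{eq:cauchy} shows that $\BP[K\mid\cG_{j_1}]\to\kappa$ in $L^1$. There are at most $T$ possible values of $I_{j_1}$. So, outside a negligible event, $G$ is within $o(1)$ of its average over the environment in $I_{j_1}$, which is $\cG_{j_1}$-measurable. As $K$ has an exponential tail, the second assertion follows. \qed

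\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Brownian increments}

Let $W$ be a two-sided Brownian motion with $W(0)=0$ and variance $2\kappa$ per unit length.

\begin{proposition}\label{prop:BM}
If $t\to\infty$ and $T\sim t^{1/(1-\delta)}$, then, locally uniformly,
\[
W_t(x):=t^{-1/3}\big(h(0,t^{2/3}x;T,0)-h(0,0;T,0)\big)\cvlaw W(x).
\]
\end{proposition}

\begin{proof}
Lemma \ref{lem:inc} gives tightness and uniform integrability. Fix points $x_j$ and reals $u_j$ with $\sum u_j=0$. Put $V=\sum u_jW_t(x_j)$ and $G=e^{i\theta V}$.

Apply Proposition \ref{prop:ibp} with $a(s)=1-s/T$. Adding one point changes $G$ by $O(t^{-1/3})$. By Lemma \ref{lem:coal}, $\tau/T\to0$, so the factor $a$ may be replaced by $1$. We obtain
\[
\IP\big[(W_t(x')-W_t(x))G\big]=i\theta\int_x^{x'}\sum_ju_j\operatorname{sgn}(x_j-v)\,\IP\big[G\,Q_{v,x_j}[K]\big]\dd v+o(1),
\]
where $Q_{v,x_j}$ is the pair started from $t^{2/3}v$ and $t^{2/3}x_j$.

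For $v\ne x_j$, this pair becomes a trial after a random shear. By \eqref{eq:Omega}, resampling an interval as in Theorem \ref{th:K} changes each free energy by $O(T^{1/3-\delta}\ln^3T)=o(t^{1/3})$. So $\IP[G\,Q_{v,x_j}[K]]=\kappa\IP[G]+o(1)$, and dominated convergence applies.

Let $U(v)=\sum_ju_j\1_{x_j>v}$. Then $V=\int U\dd W_t$ and $\sum_ju_j\operatorname{sgn}(x_j-v)=2U(v)$. Every limit of $V$ therefore satisfies
\[
\IP[Ve^{i\theta V}]=2i\theta\kappa\,\|U\|_2^2\;\IP[e^{i\theta V}].
\]
It is thus a centred Gaussian variable of variance $2\kappa\|U\|_2^2$.
\end{proof}

\subsection{Some useful facts}

Let $\mathcal L$ be the directed landscape. We use the following published results.
\begin{enumerate}
\item[(L1)] $\mathcal L$ has independent increments in time and satisfies the composition law. It has the KPZ scaling, translation, shear and reflection symmetries. Its distance to $-(x-y)^2$ on a unit square at time $1$ has tail at most $Ce^{-cu^{3/2}}$. Also $\mathcal L(0,0;x,1)=\mathcal A_2(x)-x^2$ \cite{DOV}.
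\item[(L2)] Brownian motion of variance $2$ is invariant for $\mathcal L$, up to a height shift \cite{MQR,NQR}.
\item[(L3)] $\mathcal L$ is the scaling limit of exponential last passage percolation \cite{DV}. In that model, a geodesic deviates by $u$ in rescaled units with probability at most $Ce^{-cu}$ \cite{BGZ}.
\item[(L4)] $\mathcal A_2(x)-x^2$ is the top line of the parabolic Airy line ensemble $f_1>f_2>\cdots$, which is stationary once $x^2$ is added. Given everything else, the top $k$ lines on an interval are Brownian bridges of variance $2$, conditioned to avoid each other and $f_{k+1}$ \cite{CH}. The stationary lines have sub-Gaussian increments on the diffusive scale \cite[Lemma 6.1]{DV2}. As $u\to0$, $\IP(f_1(0)-f_k(0)\le u)=u^{k^2-1+o(1)}$ \cite{Ham}.
\item[(L5)] $2^{2/3}\max_x(\mathcal A_2(x)-x^2)$ has law $F_{\mathrm{GOE}}$ \cite{Joh}, and the maximizer is unique \cite{CH}.
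\end{enumerate}
Define
\[
S^*(x,y)=(2\kappa^2)^{1/3}\,\mathcal L\big((4\kappa)^{-1/3}x,0;(4\kappa)^{-1/3}y,1\big).
\]
The constants are chosen so that $S^*$ has parabola $-(x-y)^2/2$ and local variance $2\kappa$.

\begin{lemma}\label{lem:sheets}
Every $S\in\mathfrak S\cup\{S^*\}$ has the following properties, with uniform constants.
\begin{enumerate}
\item[(S1)] The law of $\widehat S$ is invariant under translations of $\R^2$ and under $(x,y)\mapsto(-x,-y)$. Moreover $\IP(\sup_{[0,1]^2}|\widehat S|>u)\le Ce^{-cu^{2/3}}$.
\item[(S2)] Let $J_i\subset[-v,v]$ be intervals at mutual distance at least $u$, where $u,v\ge1$. The restrictions of $S$ to the squares $J_i^2$ are independent up to an error $Cv^3e^{-cu}$ in total variation.
\item[(S3)] If $W$ is independent of $S$, then $W\circ S-W\circ S(0)$ has the law of $W$, and $\IP[W\circ S(0)]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Property (S1) follows from Proposition \ref{prop:Xi} and (L1).

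For (S2), restrict the paths with both ends in $J_i$ to the $u/3$-neighbourhood of $J_i$. The restricted partition functions are independent. By \eqref{eq:Xi2} and a union bound over unit squares, they are at least half of the full ones, outside probability $Cv^2e^{-cu}$. Pass to the limit. The same argument applies to $S^*$, by (L3).

For (S3), apply Proposition \ref{prop:BM}, with time reversed, to the lengths $T$ and $T+t$. The second profile is the first one composed with an independent slab of length $t$. Laplace's method gives the invariance, with tails controlled by Lemma \ref{lem:inc} and \eqref{eq:Xi1}. For $S^*$, use (L2). By invariance, composing $W$ with $k$ copies of $S$ gives a mean height $k\,\IP[W\circ S(0)]$. By \eqref{eq:compose} or (L1), together with (S1), this is $O(k^{1/3})$. So the mean vanishes.
\end{proof}

\subsection{Evolution of a Brownian bridge}

For a large parameter $D$, let $f^S(y)=\max_{|x-y|\le D/10}(f(x)+S(x,y))$.

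\begin{lemma}\label{lem:bridge}
Let $w=D^2$. Let $f$ be a Brownian bridge of variance $2\kappa$ on $[0,w]$, whose end values differ by at most $\sqrt w\ln^2D$. The laws of $f^S$ on $[2D,w-2D]$, for any two $S\in\mathfrak S\cup\{S^*\}$, are within $e^{-D^c}$ in total variation.
\end{lemma}

\begin{proof}
Write $\approx$ for equality up to $O(e^{-D^c})$, for some $c>0$. By (S1), $W^S=W\circ S$ on $[-w,w]$ with probability $\approx1$. This remains true if $W$ is given a drift of size at most $1$. Put $\mathcal U=\exp(iu(W^S(0)-W(D)))$ and $\Phi(u)=\IP[\mathcal U]$. We first show that
\begin{equation}\label{eq:Phi}
\Phi(u)\approx\exp\big(-\kappa Du^2-\tfrac23i\kappa^2u^3\big)\quad\text{uniformly in }u\in\R.
\end{equation}

The variables $W^S(0)-W(D)$ and $W^S(2D)-W(D)$ have the same law, by reflection. They are almost independent by (S2), and their difference is almost Gaussian by (S3). So $|\Phi(u)|^2\approx e^{-2\kappa Du^2}$. We may thus assume $|u|\le D^{-1/2+c'}$, with $c'$ so small that division by $\Phi(u)$ preserves $\approx$.

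To compute $\Phi'$, write $W^S(0)-W(D)$ as
\[
\big[W^S(0)-W^S(-D)\big]+\big[W^S(-D)-W(-D)\big]-\big[W(D)-W(-D)\big].
\]
By (S2), the expectation of $\mathcal U$ times the first bracket, multiplied by $\overline{\Phi(u)}$, is
\[
\approx\IP\big[(W^S(0)-W^S(-D))\,e^{iu(W^S(0)-W^S(2D))}\big].
\]
This is $\approx0$ by (S3). The second bracket is almost independent of $\mathcal U$, and its mean is $\approx0$. The third is handled by the Cameron--Martin formula. If $\IP_\theta$ gives $W$ the drift $\theta$, we find
\[
\Phi'(u)\approx-2i\kappa\,\partial_\theta\IP_\theta[\mathcal U]\big|_{\theta=0}.
\]
Complete the square in $\theta x-x^2/2$, and use that $\widehat S(\cdot,0)$ has the law of $\widehat S(\cdot,\theta)$. For $-1\le\theta\le0$,
\[
\IP_\theta[\mathcal U]\approx e^{iu(\theta^2/2-\theta D)}\,\IP\big[e^{iu(W^S(\theta)-W(D))}\big]=e^{iu(\theta^2/2-\theta D)+\kappa u^2\theta}\,\Phi(u).
\]
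Both sides have second derivative $O(D^2)$ in $\theta$, so their first derivatives at $0$ also agree up to $\approx$. Hence $\Phi'\approx(-2\kappa Du-2i\kappa^2u^2)\Phi$, which gives \eqref{eq:Phi}.

Let $\Gamma$ be the restriction of $W^S-W^S(2D)$ to $[2D,w-2D]$. Consider the complex measure
\[
\mathcal M_{u,v}=\IP\big[e^{iu(W(D)-W^S(2D))+iv(W(w-D)-W^S(2D))};\ \Gamma\in\cdot\,\big].
\]
By (S2), $\Phi(u)\Phi(v)\mathcal M_{u,v}$ is $\approx$ the same expression with $W^S(0)$ and $W^S(w)$ in place of $W(D)$ and $W(w-D)$. The latter involves only increments of $W^S$, so by (S3) it does not depend on $S$, up to $\approx$. By \eqref{eq:Phi}, the same is true of $e^{-\kappa D(u^2+v^2)}\mathcal M_{u,v}$, in total variation norm.

This last measure is exactly the Fourier transform, in the first two coordinates, of the law of
\[
\big(W(0)-W^S(2D),\ W(w)-W^S(2D),\ \Gamma\big).
\]
Its Gaussian factor allows Fourier inversion. The resulting measure-valued densities are continuous, and they agree up to $\approx$ for any two sheets, uniformly. Now condition on $W(w)-W(0)$. This divides by a Gaussian density, which is at least $e^{-C\ln^4D}$. Finally integrate the first coordinate over $[-D^2,D^2]$; the complement has probability $\approx0$.
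\end{proof}

\subsection{Replacing one slab}

Fix $s_0\in(0,1)$ and a small $\alpha>0$. For large $N$, put
\[
D=N^\alpha,\qquad\eta=N^{-1/3}D^2,\qquad J=[-D^{1/4},D^{1/4}].
\]
Negligible now means $O(N^{-k})$ for every $k$. Exponents $C$ in powers of $D$ do not depend on $\alpha$. Let $f(x)=s^{1/3}S^*(0,s^{-2/3}x)$ with $s\in[s_0,1]$. Let $f=f_1>f_2>f_3$ be the top lines of its ensemble. By (L4), outside a negligible event,
\begin{equation}\label{eq:modulus}
|f_i(x)-f_i(y)|\le\big(|x-y|\vee N^{-1}\big)^{1/2}\ln^{3/2}N
\end{equation}
for $i\le3$ and $x,y\in2J$ with $|x-y|\le N^{-1/5}$.

\begin{lemma}\label{lem:gap}
Let $g:J\to\R\cup\{-\infty\}$ be upper semicontinuous and not identically $-\infty$. The probability that some $y\in J$ satisfies
\[
f(y)+g(y)\ge\max_J(f+g)-2\eta\quad\text{and}\quad f(y)-f_2(y)\le2\eta
\]
is at most $N^{-3/4}D^C$.
\end{lemma}

\begin{proof}
Cover $J$ by intervals of length $l=N^{-1/4}$. Fix one of them, $J_0$, and let $J_1$ be the concentric interval of length $3l$. It suffices to bound by $N^{-1}D^C$ the probability that such a $y$ lies in $J_0$.

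By (L4), $f_1-f_3\le3D\sqrt l$ at the centre of $J_0$ with probability at most $l^4D^C=N^{-1}D^C$. Otherwise, the existence of $y$ and \eqref{eq:modulus} imply that at both ends of $J_1$,
\[
f_1-f_2\le D\sqrt l,\qquad f_2\ge\max_{J_1}f_3+D\sqrt l .
\]
Such boundary values have probability at most $l^{3/2}D^C$. Given them and $f_3$, the pair $(f_1,f_2)$ on $J_1$ has density at most $2$ with respect to two bridges conditioned only to avoid each other. For such bridges, the half-sum $\Sigma$ is a Brownian bridge, and the difference is an independent three-dimensional Bessel bridge.

Cut $J_0$ into cells of length about $\eta^2D$. Let $M_i$ be the supremum of $\Sigma+g$ on cell $i$. Since $\Sigma\le f$ and $\Sigma(y)\ge f(y)-\eta$, the cell of $y$ satisfies $M_i\ge\max_{i'}M_{i'}-3\eta$. By \eqref{eq:modulus}, $f_1-f_2\le\eta D$ at its left end. For a given cell, this last event has probability at most $C(\eta D/\sqrt l)^3$, independently of $\Sigma$.

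The mean number of cells with $M_i\ge\max_{i'}M_{i'}-3\eta>-\infty$ is bounded. Indeed, add to $\Sigma$ a bump of height $4\eta$ on cell $i$, decreasing linearly to zero on the two adjacent cells. Cell $i$ becomes the strict maximizer among the cells of its parity. The bump has squared Cameron--Martin norm $O(1/D)$, so it changes probabilities by a factor at most $2$, up to a negligible term. Summing over $i$ bounds the mean number by $5$.

The total probability is thus at most $N^{-1}D^C+l^{3/2}D^C(\eta/\sqrt l)^3\le N^{-1}D^C$.
\end{proof}

\begin{proposition}\label{prop:swap}
Let $\Phi$ be bounded and Lipschitz, and let $g$ be continuous. For $S\in\mathfrak S\cup\{S^*\}$ independent of $f$, the quantity
\[
\IP\Big[\Phi\Big(\max_J\big(f\circ S^{(N)}+g\big)\Big)\Big]
\]
does not depend on $S$, up to $O(N^{-13/12}D^C)$, uniformly in $g$ and in $s\in[s_0,1]$.
\end{proposition}

\begin{proof}
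By \eqref{eq:modulus} and (S1), the following holds outside a negligible event. For $y\in J$, the maximum defining $f\circ S^{(N)}(y)$ is attained within $N^{-2/3}D/10$ of $y$, and $|f\circ S^{(N)}(y)-f(y)|\le\eta$.

Take a grid of mesh $N^{-2/3}D^2$. Let $E$ be its open $2N^{-2/3}D$-neighbourhood. We first prove the claim for an upper semicontinuous $g$ that equals $-\infty$ on $E$.

Condition on $f_2$ and on the values of $f$ on the grid. Call a grid cell \emph{good} if both end values of $f$ exceed the maximum of $f_2$ on the cell by $\eta$, and their difference obeys \eqref{eq:modulus}. By (L4), up to a negligible error, $f$ consists of independent unconditioned bridges on the good cells. By (S2) and Lemma \ref{lem:bridge}, the law of the maximum over the good cells does not depend on $S$, up to a negligible error.

Compare two sheets using the same $f$. Their maxima over $J$ differ by at most $2\eta$, and so do their maxima over the good cells. If a maximum over $J$ is attained in a bad cell, the event of Lemma \ref{lem:gap} occurs. So the two expectations differ by $O(\eta N^{-3/4}D^C)=O(N^{-13/12}D^C)$.

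Now let $g$ be continuous. Let $E_1,\dots,E_m$ be independent uniform translates of $E$, where $m=\lceil2/\alpha\rceil$. Condition on $f\circ S^{(N)}$. For $\mathcal I\subset\{1,\dots,m\}$, let $M_{\mathcal I}$ be the maximum of $f\circ S^{(N)}+g$ on $J\setminus\bigcup_{i\in\mathcal I}E_i$. Let $y_{\mathcal I}$ be the leftmost maximizer.

Build a set $\mathcal I^*$, starting from $\emptyset$. As long as possible, add an index $i$ such that $E_i$ contains $y_{\mathcal I}$ for some subset $\mathcal I$ of the current set. A fixed point lies in $E_i$ with probability $4/D$. So all indices are added with probability at most $m!\,(2^{m+2}/D)^m=O(N^{-2})$.

Otherwise $\mathcal I^*$ is a proper subset, and $M_{\mathcal I}=M_{\mathcal I\cap\mathcal I^*}$ for every $\mathcal I$. Hence
\[
\sum_{\mathcal I}(-1)^{|\mathcal I|}\Phi(M_{\mathcal I})=0 .
\]
Every term with $\mathcal I\ne\emptyset$ is covered by the first part of the proof. The claim for $\Phi(M_\emptyset)$ follows.
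\end{proof}

\subsection{Proof of Theorem \ref{th:Airy}: convergence to the Airy process}

Let $S\in\mathfrak S$, and let $g_0$ be bounded and continuous. By tightness and \eqref{eq:compose}, for each $N$ the sheet $S$ is the composition of $N$ independent copies of $\tilde S^{(N)}$, for some $\tilde S\in\mathfrak S$. Replace the first $k$ factors by independent copies of $(S^*)^{(N)}$. Call the result $S^k$, and put
\[
G_k=\max_y\big(S^k(0,y)+g_0(y)\big).
\]
Then $S^0$ has the law of $S$, and $S^N$ has the law of $S^*$.

Let $k\ge k_0:=\lceil s_0N\rceil$. Both $G_k$ and $G_{k+1}$ are of the form treated in Proposition \ref{prop:swap}. Here $f$ comes from the first $k$ factors. The function $g$ comes from $g_0$ and the last $N-k-1$ factors, and is independent of the rest. By \eqref{eq:compose}, those last factors form one rescaled element of $\mathfrak S$. So (S1) shows that restricting the maximum to $J$ causes a negligible error. Summing over $k$, for small $\alpha$,
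\[
\big|\IP[\Phi(G_{k_0})]-\IP[\Phi(G_N)]\big|=O\big(N^{-1/12+C\alpha}\big)\longrightarrow0 .
\]

The variables $G_0$ and $G_{k_0}$ differ only through the profile at time $s=k_0/N$. By (S1), both profiles equal $-x^2/(2s)$ up to an error $s^{1/6}\Lambda(1+|x|^{1/4})$, where $\Lambda$ is tight. The remaining factors contribute the same function in both cases, bounded by $\Lambda(1+|x|)$. So $G_0-G_{k_0}\to0$ in probability as $N\to\infty$ and then $s_0\to0$.

Thus $\max(S(0,\cdot)+g_0)$ and $\max(S^*(0,\cdot)+g_0)$ have the same law. Let $g_0$ decrease to a function that is finite at finitely many points. This identifies the finite-dimensional distributions of $S(0,\cdot)$ with those of $S^*(0,\cdot)$. As $S\in\mathfrak S$ was arbitrary, $S_t(0,\cdot)$ converges in law to $S^*(0,\cdot)$. By (L1), this is the theorem. \qed

\subsection{Proof of Theorems \ref{th:GOE} and \ref{th:end}: the point-to-line polymer}

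We have $Z_te^{-pt}=t^{2/3}\int\exp(t^{1/3}S_t(0,y))\,\dd y$. By Theorem \ref{th:Airy}, \eqref{eq:Xi1} and Laplace's method,
\[
t^{-1/3}(\ln Z_t-pt)\cvlaw(2\kappa^2)^{1/3}\max_x\big(\mathcal A_2(x)-x^2\big).
\]
By (L5), the limit is $(\kappa^2/2)^{1/3}$ times a variable of law $F_{\mathrm{GOE}}$. By \eqref{eq:Xi1}, the left-hand side is at most $C\,\Xi([0,t],0)^{3/2}$ in absolute value. So all moments converge, by Proposition \ref{prop:Xi}. This proves Theorem \ref{th:GOE}.

Under $\DP_t^{\beta,\om}$, the density of $t^{-2/3}B_t$ is proportional to $\exp(t^{1/3}S_t(0,y))$. By \eqref{eq:Xi1} and the uniqueness in (L5), it concentrates at the maximizer of the limiting profile. Tightness of $t^{-2/3}\sup_{s\le t}|B_s|$ then follows from \eqref{eq:Xi2}. This proves Theorem \ref{th:end}. \qed

\end{document}
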